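# The zero-one law for bounded-depth circuits and order-invariant logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that constant-depth circuits of polynomial size cannot distinguish two isomorphic random structures from two independent ones. This holds for $G(n,1/2)$, for $G(n,n^{-\alpha})$ with $\alpha$ irrational, and for relational structures that mix constant and polynomially decaying probabilities. Consequently, every isomorphism-invariant property in $\mathrm{AC}^0$ has probability close to $0$ or $1$, and order-invariant first-order logic obeys the zero-one law. We also show that every order-invariant formula is almost surely equivalent to a first-order formula without order. For $G(n,1/2)$ we find the circuit size at which the law breaks down: at every constant depth it holds for size $n^{o(\log n)}$, and it fails for size $n^{O(\log n)}$ at depth two.

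## 1. Introduction

### 1.1 Background

A first-order sentence is almost surely true or almost surely false in $G(n,1/2)$ [12, 13]. Shelah and Spencer [26] proved the same for $G(n,n^{-\alpha})$ with $\alpha$ irrational. Baldwin and Shelah [4] and Shelah [25] developed general frameworks for such laws. The aim of [25] is a zero-one law that survives expanding the structure by further relations, with constant and decaying probabilities treated together.

For $G(n,1/2)$ the law extends to finite-variable infinitary logic [19] and to choiceless polynomial time (Shelah; see [7]). Benedikt and Zhukovskii [6] extend both the dense and the sparse law to a logic with real-valued aggregation. In all these logics, every intermediate step of a computation respects the symmetries of the input.

Linear order removes this symmetry, and much less is known in its presence.

* Compton, Henson and Shelah [11] showed that probabilities of first-order sentences about ordered random graphs need not converge.
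* Shelah [24] proved the *very weak* zero-one law: the probabilities at $n$ and $n+1$ differ by $o(1)$. Boppana and Spencer [9] sharpened it. Shelah asked there for "a more direct statement" of the fact that such formulas "cannot express too much".
* A formula is *order-invariant* if it may use a linear order, but its truth on finite structures does not depend on the order chosen. Order-invariant logic is strictly stronger than first-order logic (Gurevich; see [21]). It is Gaifman local [14] and collapses to first-order logic on trees [5]. Invariant $\mathrm{AC}^0$ queries are local with polylogarithmic radius [2]. Locality gives no information on graphs of bounded diameter.
* Average-case $\mathrm{AC}^0$ lower bounds are known for particular graph properties, notably subgraph containment [1, 20, 23].
* For arbitrary properties of $G(n,1/2)$, the influence bounds of [10, 17] and [8] settle polynomial size at depth two. Total influence alone cannot settle depth three, where it may be of order $\log^2 n$, as it is for containing a clique of the critical size.

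We prove the zero-one law for all invariant properties in $\mathrm{AC}^0$. The circuits may be nonuniform, and their gates need have no symmetry. To my knowledge the result is new even for order-invariant sentences on $G(n,1/2)$.

### 1.2 Random structures

Fix a finite relational vocabulary. Each symbol $R$ has a positive arity and a group of permutations of its places. An *atom* is a symbol together with an orbit, under this group, of a tuple of distinct vertices. A *structure* $Z$ consists of a vertex set $V(Z)$ and a set $E(Z)$ of atoms. Substructures need not be induced. Let $r$ be the largest arity.

The random structure $G$ on $[n]$ contains each atom $e$ with symbol $R$ independently, with probability
$$p_e=p_R(n)=n^{-\alpha_R+o(1)}\le 1/2,\qquad \alpha_R\ge 0 .$$
Tuples with repeated entries and constant probabilities above $1/2$ are covered by a quantifier-free change of vocabulary.

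Write $\alpha_e=\alpha_R$. For finite structures $Y\subseteq Z$, put
$$v(Z/Y)=|V(Z)\setminus V(Y)|,\qquad \delta(Z)=|V(Z)|-\sum_{e\in E(Z)}\alpha_e,\qquad \delta(Z/Y)=\delta(Z)-\delta(Y).$$
Call $Z/Y$ *critical* if $v(Z/Y)\ge1$, $\delta(Z/Y)=0$, and $\delta(Y'/Y)\ge0$ whenever $Y\subseteq Y'\subseteq Z$.

**Standing assumption.** No critical pair exists.

This is the analogue of Shelah's irrationality assumption [25]. It holds whenever no combination $\sum_R m_R\alpha_R$ with nonnegative integer coefficients is a positive integer. Thus it covers constant probabilities, irrational exponents, and their generic mixtures.

For graphs it holds unless $\alpha\in(0,1]$ is rational or $\alpha=1+1/k$ for a positive integer $k$. (If $\alpha>1$, the new part of a critical pair consists of components disjoint from $Y$, each with $\delta=0$, and these must be trees.) At the excluded exponents the first-order zero-one law already fails for $p=n^{-\alpha}$ [26].

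### 1.3 Results

Circuits have AND and OR gates of unbounded fan-in, and their inputs are literals or constants. Size is the number of wires. Let $\mathcal F(s,d)$ be the class of Boolean functions computed in size at most $n^s$ and depth at most $d$. A structure is given to a circuit by the indicators of its atoms.

**Theorem A.** For all $s,d$ there is $\gamma>0$ with the following property. Let $G'$ be an independent copy of $G$, and let $\pi$ be an independent uniform permutation of $[n]$. For all large $n$ and every $f\in\mathcal F(s,d)$ whose input is a pair of structures,
$$\big|\Pr[f(G,\pi G)=1]-\Pr[f(G,G')=1]\big|\le n^{-\gamma}.$$

An $m$-ary *invariant query* assigns to each structure $H$ on $[n]$ a set $Q(H)\subseteq[n]^m$, with $Q(\pi H)=\pi Q(H)$ for every permutation $\pi$.

**Theorem B.**

1. For all $s,d$ there is $\gamma>0$ such that, for large $n$, every isomorphism-invariant $f\in\mathcal F(s,d)$ satisfies $\min(\Pr[f=0],\Pr[f=1])\le n^{-\gamma}$.
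2. For all $s,d,m,A$ there is a finite set $\Psi$ of first-order formulas with the following property. For large $n$, if $Q$ is an $m$-ary invariant query all of whose output bits lie in $\mathcal F(s,d)$, then some $\psi\in\Psi$ defines the whole relation $Q(G)$ with probability at least $1-n^{-A}$.
3. The probability of every order-invariant first-order sentence tends to $0$ or $1$. For every order-invariant formula $\varphi(\bar x)$ there is a first-order formula $\psi(\bar x)$ without order such that $\Pr[G\models\forall\bar x(\varphi\leftrightarrow\psi)]\to1$.

In parts 1 and 2 the likely value and the formula must be allowed to depend on $n$, since "$n$ is even" is in $\mathrm{AC}^0$.

**Theorem C.** There is an absolute constant $\varepsilon>0$ such that the following holds for $G=G(n,1/2)$ and large $n$. Let $f,g$ be computed by circuits of depth $d$ and size at most $S$, where
$$1\le d\le \frac{\varepsilon\ln n}{(\ln\ln n)^3},\qquad S\le n^{\varepsilon(\ln n)/d}.$$
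Then $|\operatorname{Cov}(f(G),g(\pi G))|\le n^{-1/5}$. If $f$ is isomorphism-invariant, then
$$\min(\Pr[f=0],\Pr[f=1])\le n^{-\varepsilon\ln n}.$$

**Sharpness.** At constant depth $d\ge2$, the size bound is optimal up to the constant in the exponent. Given $k$, let $n$ be least such that $G(n,1/2)$ contains a $k$-clique with probability at least $1/2$. The first moment gives $n\ge2^{(k-1)/2}$. Deleting a random vertex shows that the probability is at most $\frac12(1-k/n)^{-1}$. So this property has probability $\frac12+o(1)$ and a DNF of size $n^{(2+o(1))\log_2n}$. The depth bound is optimal up to a factor $O((\ln\ln n)^2)$, since the parity of the number of edges has polynomial-size circuits of depth $O(\ln n/\ln\ln n)$.

**Three consequences.**

* *Random graphs cannot be canonized in $\mathrm{AC}^0$.* A circuit producing canonical forms for almost all graphs would distinguish $(G,\pi G)$ from $(G,G')$. By contrast, almost all graphs can be canonized in linear time [3].
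* *Small circuits are uncorrelated with every graph property.* Let $f$ be as in Theorem C, and put $\bar f(G)=\mathbb E_\pi f(\pi G)$. Then $\operatorname{Var}\bar f=\operatorname{Cov}(f(G),f(\pi G))$. So for every graph property $\mathcal P$, of any complexity, $|\operatorname{Cov}(f,1_{\mathcal P})|=|\operatorname{Cov}(\bar f,1_{\mathcal P})|\le n^{-1/10}$.
* *Independent expansions reveal nothing about $G$.* Let $B$ be any random structure on $[n]$ in a second finite vocabulary, independent of $G$ and with permutation-invariant law. An example is a randomly placed copy of arithmetic. For every first-order sentence $\varphi$, the variance of $\Pr[(G,B)\models\varphi\mid G]$ is $n^{-\Omega(1)}$. This follows by applying Theorem A with two independent copies of $B$ wired into the circuit.

### 1.4 Method

We raise the correlation between the two input structures from $0$ to $1$. The derivative of the acceptance probability counts atoms that matter to the circuit in both structures. Differentiating again produces larger sets of such atoms. A large set must also matter to a few gates one level lower, which permits an induction on the circuit.

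The induction starts from a planting estimate at correlation zero (Section 3). The idea of tracking the part of a planted structure on which a gate depends comes from Rossman [23] and Amano [1]. The function $\delta$ and the closed sets in Section 5 come from [4, 26].

Section 6 proves Theorem C and depends only on Section 2. All results concern independent atoms. Base structures such as a successor relation, which the framework of [25] also allows, are not treated.

## 2. Tools

### 2.1 Supports

Let $f$ be a function on $\{0,1\}^I$, with any range. For a point $x$ and $X\subseteq I$, let $[x,X]$ be the subcube of points agreeing with $x$ outside $X$. The *support* $\operatorname{sp}_x(f,X)$ is the set of coordinates in $X$ on which $f|_{[x,X]}$ depends. Call $X$ *essential for $f$ at $x$* if $\operatorname{sp}_x(f,X)=X$. We use two immediate facts.

**(S1)** Supports increase with $X$. The support of a tuple of functions is the union of their supports. If $f$ is a function of $g$, its support is contained in that of $g$.

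**(S2)** If $\operatorname{sp}_x(f,X)\subseteq X'\subseteq X$, then $\operatorname{sp}_x(f,X')=\operatorname{sp}_x(f,X)$. In particular, every support is essential.

Write $p_X=\prod_{e\in X}p_e$ and $\ell=\lceil\ln^3n\rceil$.

We use Håstad's switching lemma [16] in its decision-tree form (see [22, Chapter 4]). Take a DNF or CNF of width at most $\ell$. Leave each variable free independently with probability $1/(20\ell)$, and fix the others uniformly at random. Then the restricted function has decision-tree depth greater than $\ell$ with probability at most $2^{-\ell}$.

**Lemma 1.** Let $f$ be computed by a circuit with $m$ outputs, size $S$ and depth $d$. Put $q=(20\ell)^{-d}$. Let $x$ have independent coordinates with means $0<p_e\le1/2$. Outside a set of $x$ of probability at most $S2^{-\ell/2}$, the following hold.

(a) For every $k$ with $(|I|+1)^k\le2^{\ell/2}$,
$$\sum_{\substack{|X|\le k\\ X\text{ essential for }f\text{ at }x}}p_X\le(k+2)\,(2^km\ell/q)^k .$$

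(b) Suppose all $p_e=1/2$. If $x'$ is obtained by resampling each coordinate of $x$ with probability $\theta\le q$, then $\Pr[f(x')\ne f(x)\mid x]\le m\ell\theta/q+2^{-\ell/2}$.

*Proof.* Choose $J_0\subseteq I$ by including each $e$ with probability $2p_e$. Let $x$ be uniform on $J_0$ and zero elsewhere; this gives the correct law. Obtain $J\subseteq J_0$ by retaining each element with probability $q$.

Condition on $J_0$ and apply the switching lemma once for each level. Except with probability $S2^{-\ell}$, every gate has decision-tree depth at most $\ell$ on $[x,J]$. In that case $f$ has a decision tree of depth $D=m\ell$ there. By Markov's inequality, outside the stated set of $x$, the conditional failure probability given $x$ is at most $2^{-\ell/2}$.

Fix such an $x$. The coordinates lie in $J$ independently, each with probability at least $qp_e$. Suppose the tree exists and $X\subseteq J$ is essential. For every $Y\subsetneq X$, the tree queries an element of $X\setminus Y$ at some point of $[x,Y]$, since otherwise $f|_{[x,X]}$ would depend only on $Y$. So $X$ can be built one element at a time, with at most $2^jD$ choices when $j$ elements have been chosen.

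Thus $J$ contains at most $(k+1)(2^kD)^k$ essential sets of size at most $k$. On failure it contains at most $(|I|+1)^k$. Taking expectations gives $q^k\sum p_X\le(k+1)(2^kD)^k+1$, which proves (a).

In (b), each coordinate lies in $J$ with probability exactly $q$. Generate $x'$ by resampling each coordinate of $J$ with probability $\theta/q$. If the tree exists, the value changes only if one of the at most $D$ coordinates queried at $x$ is resampled. ∎

### 2.2 Interpolation

A *$\rho$-correlated pair* $(x,y)$ is obtained by sampling $x$ and then, independently for each $e$, setting $y_e=x_e$ with probability $\rho$ and sampling $y_e$ afresh otherwise. Differentiating the product measure gives
$$\frac{d}{d\rho}\mathbb E_\rho\Phi(x,y)=\sum_ep_e(1-p_e)\,\mathbb E_\rho\big[\Phi^e_{00}+\Phi^e_{11}-\Phi^e_{01}-\Phi^e_{10}\big].\tag{1}$$
Here $\Phi^e_{ab}$ is the value of $\Phi$ with $(x_e,y_e)$ set to $(a,b)$. We call the bracket the *mixed difference* at $e$.

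**Convention for Sections 3–5.** The parameters $s,d$, the lengths of tuples and the sizes of patterns are fixed as $n\to\infty$. Asymptotic estimates are uniform over circuits, placements and $\rho$. An event is *negligible* if it has probability $n^{-\omega(1)}$. For a circuit of polynomial size and constant depth with $O(\log n)$ outputs, the sum in Lemma 1(a) is $n^{o(1)}$ outside a negligible set.

## 3. A planting estimate

Regard a pair of structures as one input $x$ on the vertex set $[n]\times\{1,2\}$. In this section $x$ is distributed as $(G,G')$.

A *pattern* is a finite structure in which each vertex is assigned side $1$ or $2$, and no atom meets both sides. A *placement* is a side-preserving injection of its vertices into $[n]\times\{1,2\}$. A pair of patterns $Y\subseteq Z$ is an *extension* if every vertex in $V(Z)\setminus V(Y)$ lies in an atom of $Z$. For a set $X$ of atoms, $Y+X$ denotes $Y$ with these atoms and their vertices added.

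Given $x$ and a placement $\sigma$ of $Z$, say that $f$ *sees* $Z/Y$ if
$$\operatorname{sp}_x(f,\sigma E(Z))\supseteq\sigma\big(E(Z)\setminus E(Y)\big).$$
From (S2) we get:

**(S3)** If $Y\subseteq Z$ and $X=\sigma^{-1}\operatorname{sp}_x(f,\sigma E(Z))$, then $f$ sees $(Y+X)/Y$ under the restriction of $\sigma$.

For $K\ge1$, let $\lambda_K$ be the least absolute value of a nonzero number $j-\sum_Rm_R\alpha_R$, where $0\le j\le K$ and $m_R\ge0$ are integers. Every bounded interval contains only finitely many such numbers, so $\lambda_K>0$.

**Lemma 2.** For all $s,d$ there is $c>0$ with the following property. Fix an extension $Z/Y$ and an integer $m$, and let $\bar g\in\mathcal F(s,d)^m$. For all $x$ outside a negligible set, and every placement $\eta$ of $Y$,
$$\Pr_\sigma[\bar g\text{ sees }Z/Y]\le n^{-\delta(Z/Y)/2-c\,v(Z/Y)+o(1)},\tag{2}$$
where $\sigma$ is a uniform placement of $Z$ extending $\eta$.

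It is essential that $c$ does not depend on $Y$, $Z$ or $m$.

*Proof.* **Step 1: few new vertices.** Let $f$ have a circuit of polynomial size and constant depth with $O(\log n)$ outputs. We show that $f$ satisfies (2) with constant $c_K=\lambda_K/(2K)$ whenever $v(Z/Y)\le K$. Abbreviate $v=v(Z/Y)$ and $\delta=\delta(Z/Y)$.

Let $f_\eta$ list the values of $f$ under all assignments to $\eta E(Y)$. Outside a negligible set, Lemma 1 applies to all the polynomially many functions $f_\eta$. If $f$ sees $Z/Y$, then $X=\sigma(E(Z)\setminus E(Y))$ is essential for $f_\eta$. Each such $X$ has $p_X=n^{\delta-v+o(1)}$ and arises from $O(1)$ of the $(1+o(1))n^v$ placements. Hence the probability is at most $n^{-\delta+o(1)}$.

Seeing $Z/Y$ implies seeing $Z/Y'$ for every intermediate $Y'$. Conditioning on the placement of $Y'$ therefore improves the bound to $n^{-\delta^*+o(1)}$, where
$$\delta^*=\max_{Y\subseteq Y'\subseteq Z}\delta(Z/Y')\ge\max(0,\delta).$$
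It remains to check that $\delta^*-\delta/2\ge c_Kv$.

* If $v=0$, then $\delta\le0$ and there is nothing to prove.
* If $v\ge1$ and $\delta^*>0$, then $\delta^*-\delta/2\ge\delta^*/2\ge\lambda_K/2$.
* If $v\ge1$ and $\delta^*=0$, then $\delta\ne0$, since otherwise $Z/Y$ would be critical. So $\delta\le-\lambda_K$.

**Step 2: chains.** Fix a chain of extensions $Y=Z_0\subseteq\dots\subseteq Z_t=Z$. Suppose the $j$th of $t$ events depends only on $x$ and the placement of $Z_j$. Suppose also that, given any placement of $Z_{j-1}$, its probability obeys the bound (2) for $Z_j/Z_{j-1}$. Expose the placement in order. Since $v$ and $\delta$ are additive, the intersection of the events obeys the bound (2) for $Z/Y$.

In particular, the lemma for single functions implies the lemma for tuples, with the same $c$. If $\bar g$ sees $Z/Y$, add the supports of $g_1,\dots,g_m$ to $Y$ in turn. By (S1) and (S3), this gives a chain ending at $Z$ in which $g_j$ sees $Z_j/Z_{j-1}$. There are only $O(1)$ possible chains.

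**Step 3: induction on $d$.** A literal or constant sees only extensions with at most one new atom, so Step 1 handles $d=0$.

Let $c'$ work for depth $d-1$. Negation does not affect supports, so assume $g=\bigvee_ig_i$, with at most $n^s$ functions $g_i\in\mathcal F(s,d-1)$. Let $w$ be the least index $i\ge1$ with $g_i=1$, or $0$ if there is none. The function $w$ has $O(\log n)$ output bits and a circuit of polynomial size and constant depth. Put $K=\lceil2s/c'\rceil$.

*Claim.* Suppose $g$ sees $Z/Y$, and $Y\subseteq Z'\subsetneq Z$. Then there is an extension $Z''/Z'$ with $Z'\subsetneq Z''\subseteq Z$ such that either

* (i) $v(Z''/Z')>K$ and some $g_i$ sees $Z''/Z'$; or
* (ii) $v(Z''/Z')\le K$ and $w$ sees $Z''/Z'$.

To prove this, identify $Z$ with its image under $\sigma$, and put $Z^i=Z'+\operatorname{sp}_x(g_i,E(Z))$. If some $v(Z^i/Z')>K$, then (i) holds by (S3). Otherwise, if some $\operatorname{sp}_x(w,E(Z^i))$ is not contained in $E(Z')$, adding it to $Z'$ gives (ii).

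Suppose neither happens. For $y\in[x,E(Z)]$, let $y'$ agree with $y$ on $E(Z')$ and with $x$ elsewhere. Define $y^i$ in the same way from $E(Z^i)$. Then for every $i$,
$$g_i(y)=g_i(y^i),\qquad w(y^i)=w(y').$$
If $g_i(y)=1$, then $w(y')=w(y^i)\ne0$, so $g(y')=1$. Conversely, if $w(y')=i\ne0$, then $w(y^i)=i$, so $g_i(y)=1$. Thus $g(y)=g(y')$ for all $y$, and $\operatorname{sp}_x(g,E(Z))\subseteq E(Z')$. Since $g$ sees the extension $Z/Y$, this forces $Z'=Z$, a contradiction. The claim is proved.

Iterating the claim gives one of $O(1)$ chains from $Y$ to $Z$. Consider one step, with $v=v(Z''/Z')$ and $\delta=\delta(Z''/Z')$. A step of type (i) has conditional probability at most
$$n^s\,n^{-\delta/2-c'v+o(1)}\le n^{-\delta/2-c'v/2+o(1)}.$$
A step of type (ii) has conditional probability at most $n^{-\delta/2-c_Kv+o(1)}$, by Step 1. These bounds exclude only polynomially many negligible sets of $x$. Step 2 now gives (2) with $c=\min(c'/2,c_K)$. ∎

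## 4. Proof of Theorem A

We prove a stronger statement with parameters, which is needed in Section 5.

Fix $U\subseteq[n]$ of bounded size. Let $\pi$ be a uniform permutation fixing $U$ pointwise. Under $\Pr_\rho$, let $(G,G^*)$ be a $\rho$-correlated pair independent of $\pi$, and let the input be $x=(G,\pi G^*)$.

Call an atom *sparse* if $\alpha_e>0$. For a set $X$ of atoms on $[n]$, with vertex set $V(X)$, put
$$\|X\|=|V(X)\setminus U|+\#\{\text{sparse atoms of }X\}.$$
A bounded set of vertices carries only boundedly many atoms, so $\|X\|\to\infty$ as $|X|\to\infty$.

Let $\widehat X$ consist of $X$ on side $1$ and $\pi X$ on side $2$. Say that $X$ is *visible* to $\bar g$ if $\operatorname{sp}_x(\bar g,\widehat X)$ contains every sparse atom of $\widehat X$ and touches every vertex of $\widehat X$ outside $U\times\{1,2\}$. Visibility thus consists of $2\|X\|$ requirements. Define
$$a_{k,j}(\bar g,\rho)=\sum_{|X|=k,\ \|X\|\ge j}p_X\Pr\nolimits_\rho[X\text{ is visible to }\bar g].$$

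**Proposition 3.** For all $s,d$ there is $\gamma>0$ such that, for all fixed $|U|,m,k,j$, all $\bar g\in\mathcal F(s,d)^m$ and all $\rho\in[0,1]$,
$$a_{k,j}(\bar g,\rho)\le n^{-\gamma j+o(1)}.\tag{3}$$

*Proof.* **Step 1: $\rho=0$.** The sets $X$ of size $k$ form $O(1)$ orbits under the permutations fixing $U$. Fix an orbit, and put $v=|V(X)\setminus U|$ and $\delta=v-\sum_{e\in X}\alpha_e$. The sum of $p_X$ over the orbit is $n^{\delta+o(1)}$.

Let $Y$ be the pattern on $U\times\{1,2\}$ with no atoms. For $X$ uniform in the orbit, $\widehat X$ is a uniformly placed copy of a fixed pattern over $Y$, independent of $x$. If $X$ is visible, then by (S3), $\bar g$ sees one of $O(1)$ extensions $Z/Y$ with $v(Z/Y)=2v$ and $\delta(Z/Y)=2\delta$. By Lemma 2 this has probability at most $\min(1,n^{-\delta-2cv+o(1)})$. So the orbit contributes at most
$$n^{\min(\delta,\,-2cv)+o(1)}.$$

Choose $\alpha_0\in(0,1]$ no larger than any positive $\alpha_R$. Let $b$ be the number of sparse atoms of $X$. If $\alpha_0b\le2v$, then $v\ge\alpha_0\|X\|/3$. Otherwise $\delta\le-\alpha_0b/2\le-\alpha_0\|X\|/3$. Hence (3) holds at $\rho=0$ with
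$$\gamma=\alpha_0\min(2c,1)/3 .$$

**Step 2: differentiation.** Fix $\pi$ and $X$, and let $\Phi$ indicate that $X$ is visible. It does not depend on the coordinates in $\widehat X$.

Suppose its mixed difference at $e$ is nonzero. Then $e\notin X$, the function $\Phi$ equals $1$ at one of the four points involved, and on these points it depends on both coordinates of $\widehat{\{e\}}$. Therefore $\operatorname{sp}_x(\bar g,\widehat{X\cup\{e\}})$ meets all the requirements for $X$ and contains both new coordinates. So $X\cup\{e\}$ is visible.

Since $\|X\cup\{e\}\|\ge\|X\|$, formula (1) gives
$$\Big|\frac{d}{d\rho}a_{k,j}\Big|\le2(k+1)\,a_{k+1,j}.$$
Integrate repeatedly and use Step 1. For every fixed $t\ge k$,
$$\sup_\rho a_{k,j}\le n^{-\gamma j+o(1)}+O\big(\sup_\rho a_{t,0}\big).\tag{4}$$

**Step 3: descent.** Put $M=\lceil n^{\gamma/4}\rceil$. Let $\mathcal H_0$ consist of the literals and constants. Let $\mathcal H_{h+1}$ consist of the functions in $\mathcal F(s,d)$ that are an AND or OR of at most $M$ members of $\mathcal H_h$.

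Any gate can be replaced by a tree of partial ANDs or ORs of fan-in $M$, and all these partial gates lie in $\mathcal F(s,d)$. Hence $\mathcal F(s,d)=\mathcal H_h$ for the constant $h=d\lceil4s/\gamma\rceil$. We prove (3) for tuples from $\mathcal H_h$ by induction on $h$, simultaneously for all $m,k,j$.

For $h=0$, the support of $\bar g$ has at most $m$ atoms. So $a_{t,0}=0$ for large $t$, and (4) applies.

Now let $\bar g\in\mathcal H_{h+1}^m$. Choose $t\ge k$ so large that $|X|=t$ implies $\|X\|>2j$. Suppose such an $X$ is visible to $\bar g$, and put $i=\|X\|$. By (S1), $X$ is visible to the tuple of all children of the members of $\bar g$, of which there are at most $mM$. Choosing one child for each requirement, we find that $X$ is visible to some $2i$-tuple of children. By induction, the sets with $\|X\|=i$ contribute to $a_{t,0}(\bar g,\rho)$ at most
$$(mM)^{2i}\,n^{-\gamma i+o(1)}=n^{-\gamma i/2+o(1)}\le n^{-\gamma j+o(1)}.$$
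There are $O(1)$ values of $i$, so (4) completes the induction. ∎

*Proof of Theorem A.* Take $U=\varnothing$. If the mixed difference of $f$ at $e$ is nonzero, then $\{e\}$ is visible to $f$. By (1) and (3),
$$\Big|\frac d{d\rho}\mathbb E_\rho f\Big|\le2a_{1,1}(f,\rho)\le n^{-\gamma+o(1)}.$$
The input has the law of $(G,G')$ at $\rho=0$ and of $(G,\pi G)$ at $\rho=1$. Integrate, and replace $\gamma$ by $\gamma/2$. ∎

## 5. Proof of Theorem B

### Part 1

Put $\mu=\Pr[f=1]$, and apply Theorem A to $(G,H)\mapsto f(G)\wedge\neg f(H)$. The two acceptance probabilities are $0$ and $\mu(1-\mu)$. ∎

### Part 2

Put $B=A+m+1$. Fix $\bar u\in[n]^m$, let $U$ be its set of entries, and let $f(G)$ indicate that $\bar u\in Q(G)$. Then $f$ is invariant under the permutations fixing $U$ pointwise.

It suffices to find a formula, from a finite list independent of $n$ and $Q$, that is correct at $\bar u$ except with probability $n^{-B}$. By invariance, the same bound then holds for every tuple with the same equality type. We finish by combining the equality types and taking a union bound over tuples.

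**Step 1: $f$ is close to a polynomial of bounded degree.** Let $G_e$ be the indicator of the atom $e$. Put $D_ef=f|_{G_e=1}-f|_{G_e=0}$ and $D_X=\prod_{e\in X}D_e$. The orthogonal expansion of $f$ is
$$f=\sum_Sb_S\prod_{e\in S}(G_e-p_e),\qquad b_S=\mathbb E\,D_Sf .$$
Let $P$ be the sum of the terms with $|S|<k$. Parseval's identity gives
$$\mathbb E(f-P)^2\le\sum_{|X|=k}p_X\,\mathbb E(D_Xf)^2 .$$

If $D_Xf(G)\ne0$, then $X$ is essential for $f$ at $G$. By invariance, $\pi X$ is essential for $f$ at $\pi G$. So at $\rho=1$, the set $X$ is visible to the pair of functions $(G,H)\mapsto(f(G),f(H))$.

Choose $k$ so that $|X|=k$ implies $\|X\|\ge(B+1)/\gamma$. Since $|D_Xf|\le2^k$, Proposition 3 gives $\mathbb E(f-P)^2\le n^{-B-1+o(1)}$. Hence
$$\Pr[\,|f-P|\ge1/4\,]\le n^{-B-1+o(1)}.\tag{5}$$

**Step 2: small closed sets exist.** Put $t=kr$. Call $C\subseteq[n]$ *closed* if $\delta(G[C'])\ge\delta(G[C])$ whenever $C\subseteq C'$ and $|C'\setminus C|\le t$.

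Start from $U$, and enlarge the current set as long as it is not closed. Each step adds at most $t$ vertices and lowers $\delta$ by at least $\lambda_t$. Put $h=\lceil(m+B+1)/\lambda_t\rceil$ and $L=m+ht$. After $h$ steps we would have a substructure with at most $L$ vertices and $\delta\le-B-1$. By the first moment, one exists with probability at most $n^{-B-1+o(1)}$. Outside this event, there is a closed $C\supseteq U$ with $|C|\le L$.

**Step 3: a closed set determines $P$.** Fix $C\supseteq U$ with $|C|\le L$, and a structure $Y$ on $C$. Let $I_C$ be the set of all possible atoms on $C$. Substituting $G[C]=Y$ into $P$ gives
$$P_Y=\sum_Xc_X\prod_{e\in X}G_e,$$
where $|X|<k$ and $X\cap I_C=\varnothing$. The coefficients are constant on orbits of the permutations fixing $C$ pointwise.

Let $f_C$ list the values of $f$ under all assignments to $I_C$. If $D_Sf\ne0$, then $S\setminus I_C$ is essential for $f_C$. Lemma 1 therefore gives
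$$\sum_X|c_X|\,p_X\le2^k\sum_{|S|<k}|b_S|\,p_{S\setminus I_C}\le n^{o(1)}.\tag{6}$$

Call $X$ *safe* if $\delta((Y+X')/Y)>0$ for every nonempty $X'\subseteq X$. If $G[C]=Y$ and $C$ is closed, then every $X$ whose monomial is nonzero at $G$ is safe. Indeed, closedness gives $\delta(Y'/Y)\ge0$ for all $Y\subseteq Y'\subseteq Y+X$. Equality for $Y'=Y+X'$ would produce a critical pair.

For an orbit $O$ of nonempty safe sets, let $N_O=\sum_{X\in O}\prod_{e\in X}G_e$. Then $\mathbb EN_O=n^{\delta((Y+X)/Y)+o(1)}$. The partial derivative with respect to a nonempty $X'\subseteq X\in O$ has expectation at most
$$n^{\delta((Y+X)/(Y+X'))+o(1)}\le n^{-\lambda_t+o(1)}\,\mathbb EN_O .$$

We apply the Kim–Vu inequality [18]. Let $N$ be a multilinear polynomial of degree at most $k$, with nonnegative coefficients, in $\nu$ independent Bernoulli variables. Suppose all its partial derivatives of positive order have expectation at most $E'\le\mathbb EN$. Then for $\xi>1$,
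$$\Pr\big[|N-\mathbb EN|>C_k\,\xi^k\sqrt{E'\,\mathbb EN}\big]=O_k(e^{-\xi}\nu^{k-1}).$$
Taking $\xi=\ln^2n$ shows that $N_O=(1+O(n^{-\lambda_t/3}))\mathbb EN_O$ outside a negligible event, simultaneously for all $C,Y,O$.

Together with (6), this shows that every closed $C\supseteq U$ with $|C|\le L$ satisfies
$$P(G)=\kappa(G[C],\bar u)+o(1),\qquad\text{where}\quad\kappa(Y,\bar u)=\sum_{X\text{ safe}}c_Xp_X .$$
For given $n$ and $f$, invariance shows that $\kappa(Y,\bar u)$ depends only on the isomorphism type of $(Y,\bar u)$.

By (5) and Step 2, except with probability $n^{-B}$, we have $f(G)=1$ exactly when

> there is a closed set $C\supseteq U$ with $|C|\le L$ and $\kappa(G[C],\bar u)>1/2$.

Closedness of a set of bounded size is first-order, and the condition on $\kappa$ selects a set of isomorphism types of bounded size. So this statement is one of finitely many first-order formulas. ∎

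### Part 3

Let $\varphi$ be an order-invariant sentence. Let $\mu(n,p)$ be its probability on $n$ vertices with probability vector $p$. Since $\varphi$ has circuits of polynomial size and constant depth, Part 1 shows that the distance from $\mu(n,p(n))$ to $\{0,1\}$ tends to zero. It remains to show that consecutive terms differ by $o(1)$.

Part 1 applies to every sequence of probability vectors with the given exponents. This includes every sequence whose $n$th term lies on the segment from $p(n)$ to $p(n+1)$. By the intermediate value theorem,
$$\mu(n,p(n))-\mu(n,p(n+1))\to0.$$

To change the number of vertices we follow [9, 24]. Fix any structure $H$ on $[2n]$. As a function of the indicator vector of $W\subseteq[2n]$, the statement $H[W]\models\varphi$ has a circuit of polynomial size and constant depth. By Lemma 1(a) with $k=1$, it is sensitive to only $n^{o(1)}$ coordinates, outside a negligible set of $W$. This remains true conditional on $|W|=n+1$, an event of probability $\Theta(n^{-1/2})$.

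So deleting a random element from a random $(n+1)$-set changes the truth value with probability $o(1)$. Averaging over $H$, drawn with probabilities $p(n+1)$, gives
$$\mu(n+1,p(n+1))-\mu(n,p(n+1))\to0 .$$
This proves the zero-one law.

Now let $\varphi(\bar x)$ be an order-invariant formula, and take $\Psi$ from Part 2. For each $\psi\in\Psi$, the sentence $\forall\bar x(\varphi\leftrightarrow\psi)$ is order-invariant, so its probability tends to $0$ or $1$. By Part 2, these finitely many limits cannot all be zero. ∎

## 6. Proof of Theorem C

In Section 4, the number of vertices being tracked doubles at each level of the circuit. To reach size $n^{\Omega(\log n)}$ we keep this number fixed at about $(\ln n)/100$, and use interpolation to halve repeatedly the number of gates needed to detect these vertices.

### 6.1 Setup

Let $K=2^T$ be the largest power of two not exceeding $(\ln n)/100$, and put $M=\lceil\sqrt n\rceil$. In the circuits for $f$ and $g$, replace each gate by a tree of partial gates of fan-in at most $M$. Each new gate is still computable in size $S$ and depth $d$. For small $\varepsilon$, the new circuits have height
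$$h\le d\lceil\log_MS\rceil\le3\varepsilon\ln n\le K/100 .$$

Relabel the inputs of the two circuits by independent uniform permutations of the vertices, keeping the same names for the gates. Evaluate the first circuit at $x$ and the second at $y$, where $(x,y)$ is an independent $\rho$-correlated pair of random graphs. All probabilities include the relabellings. The two sides play symmetric roles, and the covariance in Theorem C equals $\mathbb E_1[f(x)g(y)]-\mathbb E_0[f(x)g(y)]$.

An edge $e$ is *pivotal* for a gate $a$ at $x$ if $a(x\oplus e)\ne a(x)$. Let $P_t(a,x)$ be the set of edges pivotal for $a$ at some point within Hamming distance $t$ of $x$. Let $V_t(a,x)$ be the set of their endpoints. We have
$$V_t(a,x\oplus e)\ne V_t(a,x)\quad\Longrightarrow\quad e\in P_{t+1}(a,x).\tag{7}$$
Indeed, flipping $e$ then changes whether some edge $e'$ is pivotal at some $x\oplus R$ with $|R|\le t$. So $e$ is pivotal at $x\oplus R$ or at $x\oplus R\oplus e'$.

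By (S2), every edge of $P_t(a,x)$ lies in an essential set of size at most $t+1$. Call a graph *typical* if it and all its Hamming neighbours satisfy the conclusions of Lemma 1 for every gate. For any relabellings, a graph is atypical with probability at most $\zeta=e^{-\Omega(\ln^3n)}$. For typical $x$, Lemma 1(a) gives
$$|P_{3T}(a,x)|\le\Lambda:=\exp\big(C_0d(\ln\ln n)^2\big),$$
where $C_0$ is an absolute constant. We take $C_0$ large enough that also $\Lambda\ge\ell/q$. Since $T\le2\ln\ln n$, a small enough $\varepsilon$ ensures
$$\Lambda^{20T}\le n^{1/4}.$$
In particular $\Lambda=n^{o(1)}$. Put $\theta=\Lambda^{-3}$ and $\beta=n^{-K/3}$.

We need two observations.

**At $\rho=0$.** Let $W,W'$ be independent random vertex sets, with the law of $W'$ invariant under permutations. A union bound over the $k$-subsets of $W$ gives
$$\Pr\big[\,|W\cap W'|\ge k,\ |W|\le w,\ |W'|\le w'\,\big]\le(ww'/n)^k.\tag{8}$$

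**A one-sided derivative bound.** Let $\mathcal E$ be an event that, for given relabellings, depends on $x$ only through a set $W(x)$. Call $e$ *active* at $(x,y)$ if
$$(x,y)\in\mathcal E,\qquad(x,y\oplus e)\notin\mathcal E,\qquad W(x\oplus e)\ne W(x).$$
Then
$$\frac d{d\rho}\Pr\nolimits_\rho[\mathcal E]\le\mathbb E_\rho[\text{number of active edges}].\tag{9}$$
To see this, put $\Phi=1_{\mathcal E}$ and fix all coordinates other than $e$. If flipping $x_e$ leaves $W$ unchanged, the mixed difference vanishes. Otherwise its contribution to (1) is $\frac14[(\Phi_{00}-\Phi_{01})+(\Phi_{11}-\Phi_{10})]$. Each of the outcomes $x_e=y_e=0$ and $x_e=y_e=1$ has probability at least $1/4$. So this contribution is at most the conditional probability that $e$ is active.

### 6.2 The main estimate

For a gate $a$ of the first circuit and a gate $b$ of the second, put
$$F_{a,b}(\rho)=\Pr\nolimits_\rho\big[\,|V_T(a,x)\cap V_{2T}(b,y)|\ge K\,\big].$$
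Define $F_{b,a}$ symmetrically, using $V_T(b,y)\cap V_{2T}(a,x)$.

**Lemma 4.** For $0\le\rho\le1-\theta$, we have $F_{a,b}(\rho)\le n^{-K/4}$.

*Proof.* For a nonnegative function $u$, write
$$\|u\|=\sup_{0\le\rho\le1-\theta}e^{-2K^2\rho}u(\rho).$$
If $u'\le2K^2u+w$ with $w\ge0$, integration gives $\|u\|\le u(0)+\|w\|$.

If $b$ is an input, then $|V_{2T}(b,y)|\le2$ and $F_{a,b}=0$. Otherwise we shall prove
$$\|F_{a,b}\|\le n\cdot\max\Big(\beta,\ \max_{b'\text{ child of }b}\|F_{b',a}\|\Big).\tag{10}$$
By symmetry, the same holds with the circuits exchanged. Induction on the sum of the heights of the two gates then gives $\|F_{a,b}\|\le n^{2h}\beta$. Hence
$$F_{a,b}(\rho)\le e^{2K^2}n^{2h}\beta\le n^{K/50+K/50-K/3}\le n^{-K/4}.$$

It remains to prove (10). A *probe* is a pair $(b',R)$, where $b'$ is a child of $b$ and $R$ is a set of at most $2T$ edges. For $0\le i\le T$, let $\mathcal E_i$ be the event that some set $\mathcal B$ of at most $2^{T-i}$ probes satisfies
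$$\Big|V_{T+i}(a,x)\cap\bigcup_{(b',R)\in\mathcal B}V_i(b',y\oplus R)\Big|\ge K .$$
Put $m_i(\rho)=\Pr_\rho[\mathcal E_i]$.

*Starting the chain.* An edge pivotal for $b$ is pivotal for a child of $b$ at the same point. Choosing one probe for each of $K$ vertices shows that $F_{a,b}\le m_0$.

*The values at zero.* Each $\mathcal E_i$ implies that $V_{2T}(a,x)$ meets $\bigcup_{b'}V_{3T}(b',y)$ in at least $K$ vertices. At $\rho=0$ these sets are independent, and their laws are permutation-invariant because of the relabellings. By (8),
$$m_i(0)\le(4M\Lambda^2/n)^K+2\zeta\le\beta/2 .$$

*Halving the number of probes.* Let $i<T$, and apply (9) to $\mathcal E_i$ with $W(x)=V_{T+i}(a,x)$. At a point $(x,y)\in\mathcal E_i$, fix one witnessing set $\mathcal B$.

An active edge changes $V_{T+i}(a,x)$. Flipping it in $y$ destroys $\mathcal E_i$, so it also changes $V_i(b',y\oplus R)$ for some probe in this particular $\mathcal B$. By (7), both its endpoints lie in
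$$V_{T+i+1}(a,x)\cap\bigcup_{(b',R)\in\mathcal B}V_{i+1}(b',y\oplus R).$$
If $\mathcal E_{i+1}$ fails, splitting $\mathcal B$ into two halves shows that this set has fewer than $2K$ vertices. There are then at most $2K^2$ active edges.

In any case, the active edges lie in $P_{2T}(a,x)$, so there are at most $\Lambda$ of them when $x$ is typical. Thus
$$m_i'\le2K^2m_i+\Lambda m_{i+1}+n^2\zeta .$$
It follows that $\|m_i\|\le\beta+\Lambda\|m_{i+1}\|$, and therefore
$$\|F_{a,b}\|\le\Lambda^T(\beta+\|m_T\|).\tag{11}$$

*Removing the last shift.* For a child $b'$, let
$$\mathcal A_{b'}=\{(x,z):|V_{2T}(a,x)\cap V_T(b',z)|\ge K\}.$$
This event has probability $F_{b',a}$. If $\mathcal E_T$ holds, then $(x,y\oplus R)\in\mathcal A_{b'}$ for some probe $(b',R)$.

Take $R$ minimal, and put $z=y\oplus R$. Flipping any edge of $R$ in $z$ leaves $\mathcal A_{b'}$, so (7) gives $R\subseteq P_{T+1}(b',z)$. Given $b'$ and $(x,z)$, there are therefore at most $(\Lambda+1)^{2T}$ choices of $y$ if $z$ is typical, and at most $n^{4T}$ in any case.

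For $\rho\le1-\theta$, flipping one coordinate changes the probability of a pair by a factor of at most $2/\theta$. Consequently
$$m_T\le(2/\theta)^{2T}\sum_{b'}\big[(\Lambda+1)^{2T}F_{b',a}+n^{4T}\zeta\big]\le\Lambda^{10T}\sum_{b'}F_{b',a}+\beta .$$
Substituting this into (11) proves (10), because $2\Lambda^T+M\Lambda^{11T}\le n$. ∎

### 6.3 From $K$ vertices to one

**Lemma 5.** For every power of two $k$ with $1\le k\le K$, and every $\rho\in[0,1]$,
$$\Pr\nolimits_\rho\big[\,|V_0(f,x)\cap V_0(g,y)|\ge k\,\big]\le3n^{-k/4}.$$

*Proof.* Put $u_i(\rho)=\Pr_\rho[\,|V_i(f,x)\cap V_i(g,y)|\ge2^i\,]$. We first show, by downward induction on $i$, that $u_i\le n^{-2^i/4}$ on $[0,1-\theta]$. Lemma 4 gives the case $i=T$.

Let $i<T$ and $k=2^i$. By (8), $u_i(0)\le n^{-k/2}$. By (7), the active edges for this event lie in $P_{i+1}(f,x)\cap P_{i+1}(g,y)$. Unless the event defining $u_{i+1}$ holds, they span fewer than $2k$ vertices. So (9) gives
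$$u_i'\le2k^2u_i+\Lambda u_{i+1}+n^2\zeta .$$
Since $e^{2k^2}\le n^{k/50}$, integration yields
$$u_i\le n^{k/50}(\Lambda+2)\,n^{-k/2}\le n^{-k/4}.$$

Now let $\rho\in[0,1]$ be arbitrary. Obtain $y'$ by resampling each coordinate of $y$ with probability $\theta$. The pair $(x,y')$ has correlation $\rho(1-\theta)\le1-\theta$.

Suppose $y$ is typical. Apply Lemma 1(b) at $y$, and at $y\oplus e$ for each $e\in P_0(g,y)$. With conditional probability at least
$$1-(\Lambda+1)(\Lambda^{-2}+2^{-\ell/2})\ge1/2,$$
we have $g(y')=g(y)$ and $g(y'\oplus e)=g(y\oplus e)$ for all these $e$. Then $P_0(g,y)\subseteq P_0(g,y')$. The probability in the lemma is therefore at most $2n^{-k/4}+\zeta$. ∎

### 6.4 Conclusion

By (1) and Lemma 5 with $k=1$,
$$\Big|\frac d{d\rho}\mathbb E_\rho[f(x)g(y)]\Big|\le\tfrac14\,\mathbb E_\rho|P_0(f,x)\cap P_0(g,y)|\le\Lambda n^{-1/4}+n^2\zeta\le n^{-1/5}.$$
Integrating over $[0,1]$ proves the covariance bound.

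Suppose now that $f$ is invariant. Negating $f$ if necessary, assume $\mu=\Pr[f=1]\le1/2$. We may also assume $\mu>0$. Take $g=f$. The covariance bound gives $\mu\le2n^{-1/5}$. Lemma 5 at $\rho=1$ gives
$$\Pr[\,|V_0(f,x)|\ge k\,]\le3n^{-k/4}$$
for every power of two $k\le K$.

Put $L=\log_2(1/\mu)$. The edge-isoperimetric inequality [15] states that the points of a subset of the cube of density $\mu$ have, on average, at least $L$ neighbours outside it. Hence
$$\mu L\le\mathbb E\big[f(x)\,|P_0(f,x)|\big]\le\mu k^2/2+3n^{2-k/4}.$$

Let $k$ be the largest power of two not exceeding $\min(K,\sqrt L)$. Then $k\to\infty$, and the last inequality gives
$$\mu\le6n^{2-k/4}\le n^{-k/5}.$$
If $k<K$, then $4k^2>L\ge(k/5)\log_2n$. This implies $k>(\log_2n)/20>K$, a contradiction. So $k=K$, and
$$\mu\le n^{-K/5}\le n^{-(\ln n)/1000}.$$
This completes the proof of Theorem C. ∎
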